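\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\Ind{{\rm Ind}}
\newcommand\Res{{\rm Res}}
\newcommand\sgn{{\rm sgn}}
\newcommand\GL{{\rm GL}}
\newcommand\bG{{\bf G}}
\newcommand\bM{{\bf M}}
\newcommand\bP{{\bf P}}
\newcommand\rI{{\rm I}}
\newcommand\rM{{\rm M}}
\newcommand\rN{{\rm N}}
\newcommand\rB{{\rm B}}

\begin{document}

\title[On the poles of Langlands-Shahidi $L$-functions]{On the poles of Langlands-Shahidi $L$-functions \\ in the critical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(s,\pi,r_i)$, $1\le i\le m$, be the completed Langlands-Shahidi $L$-functions of a globally generic unitary cuspidal representation. Over any global field, we prove for $i>m/2$ that $L(s,\pi,r_i)$ is holomorphic apart from possible simple poles on the lines $\Re(s)=0$ and $\Re(s)=1$. Over number fields this includes the completed twisted symmetric and exterior square $L$-functions of $\GL_n$ and the completed $L$-function of degree $27$ of $E_6$. Neither the trace formula nor any form of the Ramanujan conjecture is assumed. For the remaining $i$, we obtain the same conclusion outside the open critical strip, and in the whole plane over function fields of characteristic $p>3$.
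\end{abstract}

\maketitle

\section*{Introduction}

The constant term of a cuspidal Eisenstein series on a maximal parabolic subgroup involves a string of $L$-functions $L(s,\pi,r_1),\ldots,L(s,\pi,r_m)$. When $\pi$ is globally generic, they can be completed at every place, by the work of Shahidi over number fields \cite{Sh90} and of Lomel\'i over function fields \cite{LoLS}. For unitary $\pi$, the completed functions are expected to have only simple poles, all on the lines $\Re(s)=0$ and $\Re(s)=1$. Over function fields, Lomel\'i proves in \cite{Lo} that they are rational. For split classical and unitary groups, he also proves that $L(s,\pi\times\tau)$ has no pole in $\Re(s)>1$ and at most a simple one at $s=1$. Our main result, Theorem~\ref{main}, is the full expected statement for every quasi-split group over every global field, provided that $i>m/2$. In particular, it covers all cases with $m=1$.

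The main difficulty lies inside the critical strip over number fields. There, Rankin-Selberg $L$-functions were treated by M\oe glin and Waldspurger \cite{MW89}. Kim showed in many cases that the completed $L$-function is entire if the inducing datum is not self-dual \cite{Ki99}. Integral representations locate the poles of \emph{partial} $L$-functions: see \cite{BG,Ta} for symmetric squares, \cite{Be} for exterior squares and \cite{Gi} for $E_6$. However, the omitted local factors may have poles in $\Re(s)\ge 1/2$, since the Ramanujan conjecture is not available. The completed untwisted squares and the completed Asai $L$-function were settled by Grbac \cite{Gr} and Grbac-Shahidi \cite{GS}, using the endoscopic classification of Arthur and Mok. As far as we know, the completed twisted squares and the completed $L$-function of $E_6$ were open. Our proof also frees the results of \cite{Gr,GS} from the classification.

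After collecting the known results that we need in \S~\ref{prelim}, we bound in \S~\ref{exponents} the exponents of unitary representations with Iwahori fixed vectors. In \S~\ref{right} we follow Kim's idea \cite{Ki00}, also used in \cite{Lo}, that a pole produces unitary local representations. We deduce that all Langlands-Shahidi $L$-functions are holomorphic for $\Re(s)>1$, with at most simple poles on $\Re(s)=1$ (Theorem~\ref{halfplane}). Earlier results of this kind, for particular groups or under temperedness hypotheses, are in \cite{Ki00,KS,Lo}. We do not need Kim's assumption on normalized intertwining operators, which is made in \cite{Lo}.

Complementary series prevent this argument from reaching the critical strip, and we use two others. The first, in \S\S~\ref{sign} and \ref{squares}, applies to the square and Asai $L$-functions. Positivity of the residual spectrum forces the residues at $s_0$ and $1-s_0$ to have the same sign, while the functional equation forces opposite signs. This use of positivity, and the way it yields the root number, come from Lapid and Rallis \cite{LR}. Here the local signs must be controlled at every real point, which we do with Vogan's signature characters \cite{Vo84}. The second argument, in \S~\ref{strip}, moves a pole to a larger group, from $E_7$ to $E_8$ in the case of degree $27$. There it violates the bound of \S~\ref{exponents}.

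In \S~\ref{ff} we return to function fields. In characteristic $p>3$ we remove the condition $i>m/2$, and so find a denominator for each of the rational functions of \cite{Lo} (Theorem~\ref{denominator}). Where the Ramanujan conjecture is known, one can argue instead as in \cite{LoLS}; see \cite{CH,OA} for recent progress on that conjecture, which we do not use.

We do not prove holomorphy in the critical strip for $i\le m/2$ over number fields, nor in characteristic $2$ or $3$. For split classical groups it follows from functoriality \cite{CKPSS,Lo}. The $L$-function of degree $56$ of $E_7$ over a number field is an example that our methods do not reach.

\section{Eisenstein series and $L$-functions over global fields}\label{prelim}

\subsection{Notation}
Let $k$ be a global field and $\bG$ a quasi-split connected reductive $k$-group, with Borel subgroup ${\bf B}={\bf TU}$. Let $\bP={\bf MN}$ be a standard maximal parabolic subgroup. Let $\tilde\alpha$ be the multiple of $\rho_{\bP}$ such that $\langle\tilde\alpha,\alpha^\vee\rangle=1$ for the absolute simple roots $\alpha$ in $\bf N$. It grades the representation ${}^L\mathfrak n=r_1\oplus\cdots\oplus r_m$ of ${}^LM$.

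We write $\mathscr L(k,\bG,\bM)$ for the set of globally generic unitary cuspidal automorphic representations of $\bM(\mathbb A_k)$. Induction is normalized, $\sigma_\lambda=\sigma\otimes|\lambda|$ for $\lambda\in\mathfrak a^*_{M,\mathbb C}$, and $\rI(s,\pi)=\Ind(\pi_{s\tilde\alpha})$. A twist of $\pi$ by an imaginary multiple of $\tilde\alpha$ translates $s$ vertically. We may therefore assume that any given point $s_0$ is real.

\subsection{Eisenstein series}
Let $E(s,f)$ be the Eisenstein series attached to $\pi\in\mathscr L(k,\bG,\bM)$. Let $w_0=w_lw_{l,\bM}$, and let
\[ \rM(s):\rI(s,\pi)\rightarrow\rI(-s,w_0\pi) \]
be the global intertwining operator. Its target is induced from the standard parabolic subgroup $\bP'$ conjugate to the opposite of $\bP$. The following is found in \S\S~IV.1 and IV.3 of \cite{MW95}.

\begin{theorem}[Langlands, Morris]\label{spectral}
Both $E(s,\cdot)$ and $\rM(s)$ are holomorphic on $\Re(s)=0$. In $\Re(s)>0$ they have the same poles, and these are simple. Let $s_0>0$ be a real pole.
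\begin{itemize}
\item[(i)] The residues of $E$ at $s_0$ are square integrable modulo the center. The constant term identifies their space with the image of $\Res_{s_0}\rM$.
\item[(ii)] We have $\bP'=\bP$ and $w_0\pi\cong\pi$, and $\Res_{s_0}\rM$ is positive semi-definite.
\end{itemize}
\end{theorem}

By (i), at a finite place $v$ the space of residues is a direct sum of irreducible unitary representations of $\bG(k_v)$, each of which embeds in $\rI(-s_0,w_0\pi_v)$.

\subsection{Langlands-Shahidi $L$-functions}
We refer to \cite{Sh88,Sh90,LoLS} for the facts in this subsection. The symbol $L(s,\pi,r_i)$ always denotes the product over all places. It converges for $\Re(s)\gg0$ and its local factors have no zeros. It is meromorphic, and
\begin{equation}\label{FE}
L(s,\pi,r_i)=\varepsilon(s,\pi,r_i)L(1-s,\tilde\pi,r_i).
\end{equation}
We have
\begin{equation}\label{constant}
\rM(s)=r(s)\bigotimes_v\rN(s,\pi_v),\qquad r(s)=\prod_{i=1}^m\frac{L(is,\pi,r_i)}{L(1+is,\pi,r_i)}.
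\end{equation}
Here $\rN(s,\pi_v)$ is the local intertwining operator divided by the local factor of $r(s)$; we leave $\varepsilon$-factors out of the normalization. It preserves the spherical vectors outside a finite set $S$ of places. If $f$ is spherical outside $S$, the Whittaker coefficient of $E(s,f)$ is
\begin{equation}\label{whittaker}
E_\psi(s,f)=W(s,f)\prod_{i=1}^mL^S(1+is,\pi,r_i)^{-1},
\end{equation}
where $W(s,\cdot)$ is the product of the local Whittaker functionals over $S$. It is entire in $s$, and is a non-zero functional for each $s$.

We use two reductions.
\begin{itemize}
\item[(R1)] For $i\ge2$ we have $L(s,\pi,r_i)=L(s,\pi_i,r_1)$ for some $\pi_i\in\mathscr L(k,\bG_i,\bM_i)$. The dual Lie algebra of $\bG_i$ is the part of that of $\bG$ in degrees divisible by $i$, so $m$ is replaced by $\lfloor m/i\rfloor$ (Proposition~4.1 of \cite{Sh90}).
\item[(R2)] The $L$-functions are compatible with restriction of scalars. They do not change if we pass to the simply connected cover of the derived group of $\bG$, and to a generic constituent of the pull-back of $\pi$.
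\end{itemize}

\subsection{Normalized intertwining operators}\label{normalized}
In this subsection $\bP$ need not be maximal. Fix a place $v$. The local $L$-functions of generic tempered representations are holomorphic for $\Re(s)>0$. Also, a standard module with generic Langlands quotient is irreducible. For these two theorems see \cite{Vo78,CS,HM,HO}, and \cite{dCHL} in characteristic $p$. Thus $\pi_v$ is induced from $\tau_\nu$, where $\tau$ is a generic tempered representation of a Levi subgroup $L\subset M$ and $\nu$ is real. The local factors of $\pi_v$ are products of those of $\tau_\nu$.

For parabolic subgroups $Q_1,Q_2$ with Levi $L$, let $\rN_{Q_2|Q_1}(\lambda)$ be the normalized operator from $\Ind_{Q_1}(\tau_\lambda)$ to $\Ind_{Q_2}(\tau_\lambda)$. It is a product of rank one operators $\rN_\beta$, indexed by the reduced roots of $Q_1\cap\overline Q_2$. We have:
\begin{itemize}
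\item[(N1)] $\rN_{Q_3|Q_2}\rN_{Q_2|Q_1}\doteq\rN_{Q_3|Q_1}$, where $\doteq$ is equality up to an entire function without zeros.
\item[(N2)] $\rN_\beta$ is holomorphic where $\Re\langle\lambda,\beta^\vee\rangle\ge0$. It is invertible where this number is zero, and a non-zero multiple of the convergent intertwining integral where it is positive.
\end{itemize}
These follow from the holomorphy of tempered $L$-factors and the formula for the Plancherel measure in terms of local coefficients; see Theorem~7.9 of \cite{Sh90}, and \S~3 of \cite{dCHL} for that formula in characteristic $p$. By (N2) and the Langlands classification:
\begin{itemize}
\item[(N3)] If $\Re(\lambda)$ lies in the closed chamber of $Q_+$, then $\Ind_{Q_+}(\tau_\lambda)$ is a direct sum of standard modules. The operator $\rN_{\overline Q_+|Q_+}$ is holomorphic at $\lambda$, and its kernel is the sum of their maximal proper submodules.
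\end{itemize}

The next lemma is a global form of an observation of Zhang \cite{Zh}.

\begin{lemma}\label{order}
Let $\rM(\lambda)$ be the global operator for the long element $w_0$, and $r(\lambda)$ the product of its rank one normalizing factors. Restrict both to a line $\lambda_0+t\mu$ with $\mu$ strictly dominant. If $r$ has a pole of order $d$ at $t=0$, then $\rM$ has a pole of order at least $d$.
\end{lemma}

\begin{proof}
At a place $v$, let $Q_M$ be the parabolic subgroup of $M$ from which $\pi_v$ is induced. Put $Q=Q_MN$ and $Q'=Q_M\overline N$. Up to translation by $w_0$, the local normalized operator is $\rN_{Q'|Q}(\nu+\lambda)$. Choose $Q_+$ with $\nu+\Re(\lambda_0)$ in its closed chamber. Then
\begin{equation}\label{sandwich}
\rN_{\overline Q_+|Q'}\,\rN_{Q'|Q}\,\rN_{Q|Q_+}\doteq\rN_{\overline Q_+|Q_+}.
\end{equation}
The two outer factors on the left involve only roots of $Q_+$, so they are holomorphic at $t=0$. The right side is non-zero there. Hence some matrix coefficient of the middle factor is non-zero or has a pole at $t=0$. Use these coefficients at $v\in S$, and spherical vectors elsewhere.
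\end{proof}

\section{On the exponents of unitary representations}\label{exponents}

In this section $G$ is a split group over a non-archimedean local field $F$, with ring of integers $\mathcal O$, maximal ideal $\mathfrak p=(\varpi)$ and residue field $\mathbb F_q$. We let $P=MN$ be any proper standard parabolic subgroup. Fix $y$ in the coroot lattice such that $\langle\alpha,y\rangle$ is zero for the roots of $M$ and positive for the roots of $N$.

\subsection{Norms of Hecke operators}
For an irreducible representation $E$ of a finite Weyl group, let $\kappa(E)$ be the scalar by which the sum of all reflections acts on $E$. For $0<t\le1$, let $W_t$ be the subgroup of the Weyl group $W$ generated by the $s_\alpha$ with $t\langle\alpha,y\rangle\in\mathbb Z$. It contains $W_M$ as a parabolic subgroup. We have $W_1=W$, and $W_t=W_M$ for all but finitely many $t$. For $E\in{\rm Irr}(W_M)$, put
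\[ b_t(E)=\max\left\{\kappa(E')-\kappa(E)\ \middle|\ E'\subset\Ind_{W_M}^{W_t}E\text{ irreducible}\right\},\qquad b(E)=\sum_tb_t(E). \]

We let $y(\varpi)$ act on the apartment as translation by $y$. Let $C_0$ be the alcove where all positive roots lie between $0$ and $1$, and $I$ its Iwahori subgroup. Normalize the basis $T_w$ of the Iwahori-Hecke algebra $\mathscr H$ so that the generators $T_s$ have eigenvalues $q^{1/2}$ and $-q^{-1/2}$. On unitary representations, $T_w^*=T_{w^{-1}}$.

A finite standard parabolic subgroup $W_K$ of the affine Weyl group gives a subalgebra $\mathscr H_K$. Its simple modules are labelled by ${\rm Irr}(W_K)$, compatibly with parabolic restriction. If $w_K$ is the longest element, then $T_{w_K}^2$ acts by $q^{\kappa(E)}$ on the module labelled by $E$ (Theorem~9.2.2 of \cite{GP}). We write $\mathscr H_M$ and $\mathscr H_W$ for the subalgebras attached to $W_M$ and $W$, and $V^I(E)$ for the $E$-isotypic part of $V^I$ under $\mathscr H_M$.

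\begin{proposition}\label{norm}
Let $V$ be a unitary admissible representation of $G$. Then $\|T_yv\|\le q^{b(E)/2}\|v\|$ for all $v\in V^I(E)$.
\end{proposition}

\begin{proof}
Let $t_1<\cdots<t_n=1$ be the values with $W_t\ne W_M$, and put $t_0=0$. Take $\eta\in C_0$ very small. Let $C_j=u_jC_0$ be the alcove containing $t_jy+\eta$, so that $u_n$ is the translation by $y$. The walls separating $C_{j-1}$ from $C_j$ are those that contain $t_jy$ but not the line $\mathbb Ry$. Hence the lengths of the elements $d_j=u_{j-1}^{-1}u_j$ add up, and
\[ T_y=T_{d_1}\cdots T_{d_n}. \]

The closure of $C_j$ contains a segment of $\mathbb Ry$ that starts at $t_jy$. Conjugating the fixers of $\mathbb Ry$ and of $t_jy$ by $u_j^{-1}$, we therefore get standard parabolic subgroups $W_{J_j}\subset W_{K_j}$. We identify this pair with $W_M\subset W_{t_j}$. The description of the separating walls gives $d_j=w_{K_j}w_{J_j}$. This element is minimal in $d_jW_{J_j}$ and conjugates $J_j$ to $J_{j-1}$, so $T_{d_j}T_s=T_{d_jsd_j^{-1}}T_{d_j}$ for $s\in J_j$. Thus $T_{d_j}$ maps the $E$-isotypic part for $\mathscr H_{J_j}$ to that for $\mathscr H_{J_{j-1}}$.

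Now $T_{d_j}^*T_{d_j}=T_{w_{K_j}}^2T_{w_{J_j}}^{-2}$. If $u$ is $E$-isotypic for $\mathscr H_{J_j}$, with isotypic components $u_{E'}$ under $\mathscr H_{K_j}$, it follows that
\begin{equation}\label{step}
\|T_{d_j}u\|^2=\sum_{E'}q^{\kappa(E')-\kappa(E)}\|u_{E'}\|^2 .
\end{equation}
Only constituents $E'$ of $\Ind_{W_M}^{W_{t_j}}E$ contribute. Apply this for $j=n,\ldots,1$.
\end{proof}

\begin{corollary}\label{bound}
Let $V$ be irreducible and unitary, and suppose that $V\hookrightarrow\Ind_P^G(\sigma_{-\xi})$, where $\xi$ is real and $\sigma$ is irreducible with unitary central character. If $\sigma^{I\cap M}$ contains the $\mathscr H_M$-module $E$, then $T_y$ has an eigenvalue of absolute value $q^{\langle\xi,y\rangle}$ on $V^I(E)$. In particular,
\[ 2\langle\xi,y\rangle\le b(E). \]
\end{corollary}

\begin{proof}
Frobenius reciprocity and Jacquet's lemma give an $\mathscr H_M$-linear surjection $V^I\rightarrow\sigma^{I\cap M}$. It transforms $T_y$ into the scalar $\sigma_{-\xi}(y(\varpi))$.
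\end{proof}

We may twist $V$ and $\sigma$ together by an element of the adjoint torus $T_{\rm ad}(F)$. This does not change $\xi$, and it permutes the hyperspecial vertices of the apartment transitively, both for $G$ and for $M$.

\subsection{Generic exponents}
The following lemma goes back to Barbasch and Moy \cite{BM94}. We include a proof valid in any characteristic.

\begin{lemma}\label{steinberg}
Let $V$ be irreducible and generic, with $V^I\ne0$. After a twist by $T_{\rm ad}(F)$, the space $V^I$ contains the sign character of $\mathscr H_W$.
\end{lemma}

\begin{proof}
Twist so that, for each simple $\alpha$, the generic character $\psi$ is trivial on $U_\alpha(\mathfrak p)$ and non-trivial on $U_\alpha(\mathcal O)$. Since $G=U\,N_G(T)\,I$, the Whittaker functional is non-zero on a vector $v$ fixed by the Iwahori subgroup $I'$ of some alcove of the apartment. Then $\psi$ is trivial on $I'\cap U$. So $I'$ contains no $U_\alpha(\mathcal O)$ with $\alpha$ simple, and hence $I'\supset\overline U(\mathcal O)$. The vector $\int_{U(\mathcal O)}\psi(u)^{-1}uv\,du$ is therefore non-zero and fixed by the first congruence subgroup $K_1$. Thus $V^{K_1}$ has a generic constituent for $G(\mathbb F_q)$. But $V^{K_1}$ is a subquotient of $\Ind_{B(\mathbb F_q)}^{G(\mathbb F_q)}1$, whose only generic constituent is the Steinberg representation.
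\end{proof}

Let $x$ be a rational combination of roots such that $\langle x,\alpha^\vee\rangle$ is zero for the roots of $M$ and at least $1$ for the roots of $N$. We view $x$ in the Cartan subalgebra $\mathfrak t^\vee$ of the semisimple dual Lie algebra $\mathfrak g^\vee$, with its Killing form. For the rest of this section, $y$ is a positive multiple of the linear form $(x,\cdot)$. Thus $\langle x,y\rangle=|x||y|$.

\begin{lemma}\label{sgnbound}
We have $b(\sgn)\le2\langle x,y\rangle$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the product of the positive coroots of $M$, a polynomial on $\mathfrak t^\vee$. We use Lusztig's $a$-function; see Chapters~4 and 5 of \cite{Lu84}. It reverses the order $\le_{LR}$ on two-sided cells, as does tensoring with $\sgn$, and
\begin{equation}\label{kappa}
\kappa(E')=a(E'\otimes\sgn)-a(E').
\end{equation}
Hence $\kappa$ is non-decreasing for $\le_{LR}$. The constituents of $\Ind_{W_M}^{W_t}\sgn$ lie in cells below or equal to the cell of the longest element of $W_M$. The irreducible Macdonald representation of $W_t$ generated by $\Delta$ lies in that cell. So it attains the maximum that defines $b_t(\sgn)$. A root $\alpha$ of $N$ has $s_\alpha\in W_t$ for exactly $\langle\alpha,y\rangle$ values of $t$. Summing over $t$, we get
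\[ D\Delta=b(\sgn)\Delta,\qquad\text{where } D=\sum_{\alpha>0}\langle\alpha,y\rangle s_\alpha . \]

Let $e$ be a Richardson element of the nilradical $\mathfrak n^\vee$ of the dual parabolic subalgebra $\mathfrak p^\vee$, and $(e,h,f)$ an $\mathfrak{sl}_2$-triple. Let $X=H^*(\mathcal B_e)^{A(e)}$ be the part of the cohomology of the Springer fiber fixed by the component group, with $W$ acting trivially on $H^0$. By \cite{BoM}, the $\sgn$-isotypic part of $H^*(\mathcal B_e)$ under $W_M$ is, up to a shift, the cohomology of the set of conjugates of $\mathfrak p^\vee$ whose nilradical contains $e$. This set is finite, and $A(e)$ acts on it transitively. So the $\sgn$-isotypic part $X(\sgn)$ is a line. It is spanned by the image of $\Delta$, which is non-zero on $P^\vee/B^\vee\subset\mathcal B_e$. Hence $D$ acts on $X(\sgn)$ by $b(\sgn)$.

The action of $W$ on $X$ extends to the graded Hecke algebra with relations $z\,s_\alpha-s_\alpha\,s_\alpha(z)=\langle\alpha,z\rangle$, for $\alpha$ simple and $z\in(\mathfrak t^\vee)^*$, in such a way that all weights are $W$-conjugate to $h/2$ \cite{Lu88}. In this algebra
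\[ D=y-w_l\cdot w_l(y)\cdot w_l; \]
see \S~2 of \cite{BCT}, where $D$ enters a Casimir inequality. Both $D$ and $y$ commute with $W_M$, so both terms on the right preserve the line $X(\sgn)$. Their eigenvalues have absolute value at most $|h||y|/2$. Therefore $b(\sgn)\le|h||y|$.

It remains to show that $|h|\le2|x|$. Choose a compact form of $\mathfrak g^\vee$ for which $f=e^*$. By the Iwasawa decomposition, $x$ has a Hermitian $P^\vee$-conjugate $x'$. The eigenvalues of ${\rm ad}(x')$ on $\mathfrak n^\vee$ are at least $1$, so
\[ |h|^2=([h,e],f)=2\|e\|^2\le2([x',e],f)=2(x',h)\le2|x||h|.\qedhere \]
\end{proof}

\begin{theorem}\label{localbound}
Let $\sigma$ be an irreducible generic representation of $M$ with Iwahori fixed vectors and unitary central character. Let $s$ be real, and suppose that $\Ind_P^G(\sigma_{-sx})$ has an irreducible unitary subrepresentation $V$. Then $s\le1$. If $V$ is generic, then $s<1$.
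\end{theorem}

\begin{proof}
The first claim follows from Lemma~\ref{steinberg} for $M$, Corollary~\ref{bound} and Lemma~\ref{sgnbound}.

Suppose that $V$ is generic, and twist it as in Lemma~\ref{steinberg}. Let $V'\subset V^I$ be an eigenspace of $T_y$ whose eigenvalue has absolute value $q^{s\langle x,y\rangle}$. It is stable under $\mathscr H_M$ and under Bernstein's commutative subalgebra $\mathscr A\ni T_y$. Since $\mathscr H=\mathscr H_W\mathscr A$, we have $V^I=\mathscr H_WV'$. So the sign idempotent of $\mathscr H_W$ is non-zero on $V'$, and hence on some $v\in V'\cap V^I(\sgn)$. For $j=n$ we have $W_{K_n}=W$, and the term $E'=\sgn$ occurs in \eqref{step} with $u=v$. As $P\ne G$, this term does not attain the maximum $b_1(\sgn)$. The inequality of Proposition~\ref{norm} is thus strict for $v$, which gives $s<1$.
\end{proof}

\section{Holomorphy to the right of the critical strip}\label{right}

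\begin{theorem}\label{halfplane}
Let $\pi\in\mathscr L(k,\bG,\bM)$. Then $\rM(s)$ is holomorphic for $\Re(s)>1$. Each $L(s,\pi,r_i)$ is holomorphic for $\Re(s)>1$, has at most simple poles on $\Re(s)=1$, and has no zeros in $\Re(s)\ge2$.
\end{theorem}

\begin{proof}
Choose a finite place $v$ where $\bG$ splits and $\pi_v$ is unramified. We apply Theorem~\ref{localbound} at $v$ to the space of residues in Theorem~\ref{spectral}, taking for $x$ the element $\tilde\alpha$ of $\bP'$. It shows that $\rM(s)$ has no pole in $\Re(s)>1$. It also shows that residues on $\Re(s)=1$ have no Whittaker coefficient. So $E_\psi(s,f)$ is holomorphic for $\Re(s)\ge1$.

By (R1) and induction on $m$, we may assume the claims for $i\ge2$. Put $\Lambda(s)=L(s,\pi,r_1)$. On $\Re(s)\ge1$, the function $r(s)$ is then $\Lambda(s)/\Lambda(1+s)$ times a function without zeros or poles. By Lemma~\ref{order}, this quotient is holomorphic for $\Re(s)>1$ and has at most simple poles on $\Re(s)=1$. Starting from $\Re(s)\gg0$ and moving left in steps of length one, we obtain the same for $\Lambda$.

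Finally, suppose that $\Lambda(1+s_0)=0$ with $\Re(s_0)\ge1$. The inverses of local factors are entire, so $\prod_iL^S(1+is,\pi,r_i)$ vanishes at $s_0$. By \eqref{whittaker}, some $E_\psi(s,f)$ has a pole at $s_0$, which we have excluded.
\end{proof}

\section{On the sign of normalized intertwining operators}\label{sign}

In this section $F$ is a local field of characteristic zero, possibly archimedean. The pair $(\bG,\bM)$ is one of
\begin{equation}\label{siegel}
\begin{gathered}
({\rm GSpin}_{2n+1},\GL_n\times\GL_1),\qquad({\rm GSpin}_{2n},\GL_n\times\GL_1),\\
({\rm U}_{2n},\Res\,\GL_n),\qquad(\GL_{2n},\GL_n\times\GL_n).
\end{gathered}
\end{equation}
All of them have $m=1$. We assume that $\bP'=\bP$, and fix a generic character $\psi$ of $U$. Let $\sigma$ be an irreducible generic unitary representation of $M$ with $w_0\sigma\cong\sigma$. Composing $\rN(s,\sigma)$ with a suitably scaled isomorphism $w_0\sigma\rightarrow\sigma$, we obtain an operator
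\[ \rB(s):\rI(s,\sigma)\rightarrow\rI(-s,\sigma) \]
that is self-adjoint in the compact picture for real $s$. It defines an invariant Hermitian form $h_s=\langle\rB(s)\cdot,\cdot\rangle$ on $\rI(s,\sigma)$.

\subsection{The kernel of $\rB(s)$}
By the description of the generic unitary dual of general linear groups, $\sigma=\Ind(\delta_\nu)$. Here $\delta$ is a discrete series representation of a Levi subgroup, and the exponents of $\nu$ on the general linear blocks lie in $(-1/2,1/2)$. We use \S~\ref{normalized} with $\tau=\delta$.

\begin{lemma}\label{kernel}
For $s\ge0$ the operator $\rB(s)$ is holomorphic. The representation $\rI(s,\sigma)$ is a direct sum of standard modules, and $\ker\rB(s)$ is the sum of their maximal proper submodules. Moreover, $\rB(0)$ is invertible.
\end{lemma}

\begin{proof}
Each rank one operator $\rN_\beta$ involves a single $L$-function $L(z,\delta,r_\beta)$. At $\nu+s\tilde\alpha$, its variable satisfies $|z|<1$ for the roots of $M$, and $|z-s|<1$ for the roots of $N$.

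If $0<z<1$, then $L(1-z,\tilde\delta,r_\beta)$ is finite, and so is the local coefficient. The rank one Langlands quotient is then generic, so the standard module is irreducible. With (N1) and (N2), this shows that $\rN_\beta$ is holomorphic and invertible for $|z|<1$.

The outer factors on the left of \eqref{sandwich} involve only roots of $Q_+$ that lie in $M$ or in $\overline N$. For these we have $0\le z<1$. So the outer factors are isomorphisms, and (N3) applies. At $s=0$ all roots have $|z|<1$.
\end{proof}

Thus the unitary representation $\rI(0,\sigma)$ is a sum of irreducible standard modules. Exactly one of them is $\psi$-generic, and $\rB(0)$ acts on it by a non-zero real scalar. Let $\eta(\rB)$ be the sign of this scalar.

\subsection{Signatures}
Let $\phi$ be a finite linear combination of multiplicities $V\mapsto\dim{\rm Hom}_K(\rho,V)$, where each $\rho$ is an irreducible representation of a compact subgroup $K$. We take the groups $K$ to be open if $F$ is non-archimedean, and equal to a fixed maximal compact subgroup otherwise. If $h$ is an invariant Hermitian form on $V$, we define $\phi(V,h)$ by replacing each multiplicity with the signature of $h$ on the multiplicity space. By signature we mean the positive index minus the negative index.

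We recall two facts from \cite{Vo84}; see \cite{BM89} for their use with $p$-adic groups.
\begin{itemize}
\item[(S1)] If $V$ has finite length, then $\phi(V,h)$ is a sum of terms $\phi(J,h_J)$, where the $J$ are irreducible Hermitian subquotients of $V$.
\item[(S2)] Let $h_t$ be an analytic, generically non-degenerate family of invariant forms on a family of induced representations. Let $V=V_0\supset V_1\supset\cdots$ be the Jantzen filtration at $t_0$, so that $V_1$ is the radical of $h_{t_0}$. Then $V_j/V_{j+1}$ carries an invariant form $h^{(j)}$, and the value of $\phi$ on $h_{t_0\pm\epsilon}$ is $\sum_j(\pm1)^j\phi(V_j/V_{j+1},h^{(j)})$ for small $\epsilon>0$.
\end{itemize}
Call an irreducible representation $J$ \emph{negligible} if $\phi(J)=0$ and $\phi(J,h)=0$ for every invariant form $h$ on $J$. By (S1) and (S2), the value of $\phi$ on $h_t$ is constant on any interval where all constituents of the radicals are negligible.

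\begin{lemma}\label{functional}
We can choose $\phi$ such that:
\begin{itemize}
\item[(i)] every constituent of $\ker\rB(s)$, $s\ge0$, is negligible;
\item[(ii)] $\phi$ is non-negative on the constituents of $\rI(0,\sigma)$, and positive on the $\psi$-generic one.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be archimedean. The lowest $K$-types of $\Ind(\delta_\lambda)$ do not depend on $\lambda$. The constituents containing one of them are exactly the Langlands quotients (\S~2 of \cite{Vo84}). By Lemma~\ref{kernel}, we can take for $\phi$ the sum of their multiplicities.

Let $F$ be non-archimedean, and let $\mathfrak s$ be the Bernstein component of $\rI(0,\sigma)$. Fix a Weyl invariant norm on real exponents. For a standard module $\Ind(\tau_\lambda)$, with $\tau$ tempered and $\lambda$ real, let $n$ be the norm of the real part of the cuspidal support of $\tau$. We attach the same number to its Langlands quotient. It takes finitely many values on $\mathfrak s$, since only finitely many discrete series are involved up to unramified twist. The sum $n^2+|\lambda|^2$ depends only on the cuspidal support. Every constituent of the maximal proper submodule has smaller $|\lambda|$ (XI.2.13 of \cite{BW}), and hence larger $n$. The standard modules in Lemma~\ref{kernel} all have the same value $n_0$.

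Standard modules form a basis of the Grothendieck group. Define a linear form $\phi$ to be $1$ on the $\psi$-generic standard modules in $\mathfrak s$ with $n=n_0$, and $0$ on the others. Then (ii) holds.

We check that $\phi$ is a combination of multiplicities. For tempered $\tau$ and any complex $\lambda$, the class of $\Ind(\tau_\lambda)$ is a sum of standard modules. Their common value of $n$ is independent of $\lambda$. So is the number of $\psi$-generic ones, by Rodier's theorem. Hence $\phi(\Ind(\rho_\lambda))$ is independent of $\lambda$ for every irreducible representation $\rho$ of every Levi subgroup $L$. By the trace Paley-Wiener theorem \cite{BDK}, $\phi$ is the trace of a function $f\in C_c^\infty(G)$.

By the independence of $\lambda$, the restriction of the constant term $f_L$ to a non-zero fiber of $H_L:L\rightarrow\mathfrak a_L$ has trace zero in all irreducible representations. By the density theorem \cite{Ka}, its orbital integrals vanish. Therefore the regular orbital integrals of $f$ vanish off the open and closed set of compact elements. By the Weyl integration formula, we may assume that $f$ is supported in this set. Then $f$ is a finite sum of functions supported in compact open subgroups, and $\phi$ has the required form. (Compare \cite{Dat}.)

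For (i), we show by descending induction on $n$ that every irreducible $J$ in $\mathfrak s$ with $n>n_0$ is negligible. Let $\Ind(\tau_\lambda)$ be its standard module. The form $\phi$ vanishes on this module and, by induction, on its maximal proper submodule. So $\phi(J)=0$. If $J$ is tempered, its non-zero invariant forms are definite, and $J$ is negligible.

Suppose that $J$ is not tempered and has a non-zero invariant form $h$. By the Knapp-Zuckerman description of Hermitian Langlands quotients, $h$ is given by the long intertwining operator. That operator defines a family of forms on $\Ind(\tau_{t\lambda})$, $0<t\le1$, meromorphic at $t=0$. The radicals are the maximal proper submodules. By induction, the value of $\phi$ on these forms is constant. Multiply the family by a power of $t$, and apply (S1) and (S2) at $t=0$. We find that $\phi(J,h)$ is a sum of terms $\pm\phi(J',h')$, with $J'\subset\Ind(\tau)$ tempered and with the same value of $n$ as $J$. These terms vanish.
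\end{proof}

\begin{proposition}\label{localsign}
If $s_1>0$ and $\rB(s_1)$ is semi-definite, then its sign is $\eta(\rB)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{kernel}, $\rB(s_1)\neq0$; let $\eta'$ be its sign. By Lemma~\ref{functional}(i), $\phi(\rI(s,\sigma),h_s)$ is constant for $s\ge0$, and its value at $s_1$ is
\[ \eta'\phi(\rI(s_1,\sigma))=\eta'\phi(\rI(0,\sigma)). \]
Write $\rI(0,\sigma)=\bigoplus J_l$, with $\rB(0)$ acting on the irreducible summand $J_l$ by a scalar of sign $\eta_l$. Then $\sum\eta_l\phi(J_l)=\eta'\sum\phi(J_l)$. By Lemma~\ref{functional}(ii), the generic summand has $\eta_l=\eta'$.
\end{proof}

\section{Twisted square and Asai $L$-functions}\label{squares}

In this section $k$ is a number field.

\subsection{Residues and root numbers}
Let $(\bG,\bM)$ be as in \eqref{siegel}, and let $\pi\in\mathscr L(k,\bG,\bM)$. The local factors of $\Lambda(s)=L(s,\pi,r_1)$ agree with those of the local Langlands parameters \cite{He}. Suppose that $\bP'=\bP$ and $w_0\pi\cong\pi$. Then $r_1$ composed with each parameter is self-dual. Hence $\Lambda$ is real on the real axis, positive for $s\gg0$, and
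\begin{equation}\label{selfdual}
\Lambda(s)=\epsilon\,C^{1/2-s}\Lambda(1-s),\qquad\epsilon=\pm1,\quad C>0.
\end{equation}

\begin{proposition}\label{residues}
In this situation, assume that $\Lambda$ has no zeros in $(1,\infty)$.
\begin{itemize}
\item[(i)] If $\epsilon=1$, then $\Lambda$ has no pole in $(0,1)$.
\item[(ii)] If $\Lambda$ has a pole at $s=1$, then $\epsilon=1$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem~\ref{halfplane}, $\Lambda$ is finite and positive on $(1,\infty)$. By multiplicity one for $\bM$, the operator $\rM(s)$ acts on the compact picture of $\rI(s,\pi)$. It is self-adjoint for real $s$. On the vectors that are spherical outside $S$, we can write \eqref{constant} as
\[ \rM(s)=r(s)\bigotimes_{v\in S}\rB_v(s),\qquad r(s)=\frac{\Lambda(s)}{\Lambda(1+s)}, \]
with $\rB_v$ as in \S~\ref{sign}. Put $\eta=\prod_{v\in S}\eta(\rB_v)$.

Let $s_1>0$ be a pole of $\Lambda$. Each $\rB_v$ is holomorphic and non-zero at $s_1$. By Theorem~\ref{spectral}, the pole is simple and $\Res_{s_1}r\cdot\bigotimes\rB_v(s_1)$ is positive semi-definite. So each $\rB_v(s_1)$ is semi-definite, and Proposition~\ref{localsign} gives
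\begin{equation}\label{positive}
\eta\,\Res_{s_1}\Lambda>0.
\end{equation}

If $s_0\in(0,1)$ is a pole, so is $1-s_0$, and \eqref{selfdual} gives
\[ \Res_{s_0}\Lambda=-\epsilon\,C^{1/2-s_0}\,\Res_{1-s_0}\Lambda. \]
By \eqref{positive} the two residues have the same sign, so $\epsilon=-1$. This includes the case $s_0=1/2$, and proves (i).

For (ii) we follow \cite{KeS,LR}. The residue of $\Lambda$ at $1$ is positive, so $\eta=1$. The local factors are finite at $1$, by the bound on exponents in \S~\ref{sign}. So $L^S(1+s,\pi,r_1)^{-1}$ has a simple zero at $s=0$. Insert \eqref{whittaker} in the functional equation $E(s,f)=E(-s,\rM(s)f)$ and compare first derivatives at $s=0$. This gives
\[ W(0,f)=-W(0,\rM(0)f). \]
The functional $W(0,\cdot)$ is non-zero and factors through the generic summands, on which $\rM(0)$ acts with the sign of $r(0)\eta$. Therefore $r(0)<0$. On the other hand, \eqref{selfdual} gives $r(0)=-\epsilon C^{1/2}$.
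\end{proof}

\subsection{Holomorphy}
Let $\tau$ be a unitary cuspidal representation of $\GL_n(\mathbb A_k)$, $n\ge2$, and $\chi$ a unitary Hecke character. Put
\[ \Lambda^+(s)=L(s,\tau,{\rm Sym}^2\otimes\chi),\qquad\Lambda^-(s)=L(s,\tau,\wedge^2\otimes\chi),\qquad\tau'=\tau\otimes\chi. \]
Alternatively, let $K/k$ be a quadratic extension and $\tau$ a unitary cuspidal representation of $\GL_n(\mathbb A_K)$. In this case $\Lambda^\pm$ are the two Asai $L$-functions of $\tau$, and $\tau'$ is its Galois conjugate. Each $\Lambda^\pm$ arises from one of the first three pairs in \eqref{siegel}, and \cite{He} gives
\begin{equation}\label{factor}
\Lambda^+(s)\Lambda^-(s)=L(s,\tau\times\tau').
\end{equation}

\begin{theorem}\label{squarethm}
The completed $L$-functions $\Lambda^+$ and $\Lambda^-$ have no poles in $0<\Re(s)<1$.
\end{theorem}

\begin{proof}
Both are holomorphic for $\Re(s)>1$, by Theorem~\ref{halfplane}. The right side of \eqref{factor} is a convergent Euler product there, so neither has a zero in this region.

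Suppose that one of them has a pole $s_0$ in the strip. By \eqref{FE} and a twist, we may assume that $s_0$ is real and $1/2\le s_0<1$. By Lemma~\ref{order}, the corresponding $\rM(s)$ has a pole at $s_0$. So $\bP'=\bP$ and $w_0\pi\cong\pi$, which means that $\tau'\cong\tilde\tau$. All three functions in \eqref{factor} then satisfy an equation of the form \eqref{selfdual}.

The function $L(s,\tau\times\tilde\tau)$ has a pole at $s=1$, and hence so does one of $\Lambda^\pm$. By Lemma~\ref{order} and Theorem~\ref{spectral}, the inducing data of these two functions are self-dual. Proposition~\ref{residues}(ii) shows that both have root number $1$. By \eqref{factor}, so does the third function. The pole at $s_0$ now contradicts Proposition~\ref{residues}(i).
\end{proof}

\section{On holomorphy in the critical strip}\label{strip}

We again let $k$ be any global field.

\subsection{Standard $L$-functions of even spin groups and of $E_6$}

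\begin{proposition}\label{standard}
Let $\bG$ be simply connected, with $(\bG,\bM)$ of absolute type $(D_n,D_{n-1})$, $n\ge4$, or $(E_7,E_6)$. Let $\pi\in\mathscr L(k,\bG,\bM)$. Then $\Lambda(s)=L(s,\pi,r_1)$ has no poles in $0<\Re(s)<1$.
\end{proposition}

\begin{proof}
Here $m=1$. By \eqref{FE} and a twist, it is enough to exclude a real pole $s_0$ with $1/2\le s_0<1$. Suppose that there is one. The pole of $r(s)$ at $s_0$ is simple by Lemma~\ref{order}, so $\Lambda(1+s_0)\ne0$.

\emph{Step 1: a residual representation of a larger group.} Let $\alpha$ be the simple root outside $\bM$, and attach a new node $\gamma$ to $\alpha$ in the Dynkin diagram. We obtain a simply connected quasi-split group $\bG^\sharp$ of type $D_{n+1}$ or $E_8$. It has a maximal Levi subgroup $\bf H$ with derived group $\bG$, and a Levi subgroup $\bM^\sharp=\bM\times\gamma^\vee(\GL_1)$ of corank two. Put
\[ \pi^\sharp=\pi\otimes1,\qquad\lambda_0=s_0\omega_\alpha+\omega_\gamma,\qquad\lambda=\lambda_0+t(\omega_\alpha+\omega_\gamma), \]
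where $\omega_\alpha,\omega_\gamma$ are the fundamental weights of $\bG^\sharp$.

We record a positive relative root by its coefficients $(a,c)$ on $\alpha$ and $\gamma$. These are
\[ (0,1),\ (1,0),\ (1,1),\ (2,1),\quad\text{and for $E_8$ also }(3,1),\ (3,2). \]
Each gives a rank one operator with a single $L$-function, evaluated at $as_0+c$ when $t=0$. For $(0,1)$ this is the completed zeta function of $k$, and for $(1,0)$ it is $\Lambda$. For $(1,1)$ it is again $\Lambda$, because $s_\gamma$ fixes $\pi^\sharp$. For the other roots, $as_0+c\ge2$.

The two simple roots thus contribute simple poles at $t=0$, both to the operators and to their normalizing factors. By Theorem~\ref{halfplane}, the other operators are holomorphic. By the same theorem and $\Lambda(1+s_0)\neq0$, their normalizing factors are finite and non-zero. Lemma~\ref{order} shows that the long operator $\rM(w^\sharp,\lambda)$ has a double pole. Every other $\rM(w,\lambda)$ has at most a simple pole, since only $w^\sharp$ inverts both simple roots.

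Hence $t^2E(\lambda,f)$ is holomorphic at $t=0$, and the only cuspidal exponent of its value is $w^\sharp\lambda_0=-\lambda_0$. This value is square integrable by Langlands' criterion (I.4.10 and I.4.11 of \cite{MW95}). So the image of the leading coefficient of $\rM(w^\sharp,\lambda)$ is non-zero and unitarizable.

Factor $\rM(w^\sharp,\lambda)$ so that the operator for $({\bf H},\bM^\sharp)$ is applied last. That operator is evaluated at $s_0$ and accounts for one of the two poles. The image therefore lies in $\Ind(\Pi_{-\xi})$. Here $\Pi$ is a space of residues at $s_0$ on $\bf H$, as in Theorem~\ref{spectral}, and $\xi$ is the projection of $\lambda_0$ to $\mathfrak a_H^*$.

Choose a finite place where $\bG^\sharp$ splits and $\pi$ is unramified. At this place we obtain irreducible unitary representations $V^\sharp$ of $G^\sharp$ and $V$ of $H$, with
\[ V^\sharp\hookrightarrow\Ind^{G^\sharp}(V_{-\xi}),\qquad V\hookrightarrow\Ind^H(\sigma_{-s_0\tilde\alpha}). \]
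The representation $\sigma$ is generic and unitary, and has Iwahori fixed vectors.

\emph{Step 2: the types of $V$.} We apply \S~\ref{exponents} to $H$, taking for $y$ twice the fundamental coweight of $G$ attached to $\alpha$. Then $W_t=W$ for $t=1/2$ and $t=1$, and $W_t=W_M$ otherwise. We use the notation of Chapter~13 of \cite{Ca}. The constituents of $\Ind_{W_M}^W\sgn$, and the differences $\kappa(E')-\kappa(\sgn)$, are
\[
\begin{array}{lll}
D_n: & \{21^{n-2},\emptyset\},\ \{1^{n-1},1\},\ \{1^n,\emptyset\}; & 2,\ 0,\ 2-2n;\\[2pt]
E_7: & \phi_{21,36},\ \phi_{27,37},\ \phi_{7,46},\ \phi_{1,63}; & 3,\ 1,\ -9,\ -27.
\end{array}
\]
In type $D$, induction adds a box to a bipartition, and $\kappa$ increases by twice the content of that box. In type $E_7$, formula \eqref{kappa} gives $\kappa=-33,-35,-45,-63$, while the sign character of $W(E_6)$ has $\kappa=-36$. In each row, the first difference equals $\langle\tilde\alpha,y\rangle$.

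Twist $\sigma$ as in Lemma~\ref{steinberg}. Suppose that, for both algebras $\mathscr H_{K_1}$ and $\mathscr H_{K_2}$ in the proof of Proposition~\ref{norm}, only the first of the listed constituents occurs in $V^I$. By \eqref{step}, $T_y$ then multiplies all norms on $V^I(\sgn)$ by exactly $q^{\langle\tilde\alpha,y\rangle}$. Corollary~\ref{bound} gives $s_0=1$, which is false.

So another listed constituent $E$ occurs for one of the two algebras. Both belong to hyperspecial vertices. After a twist by the adjoint torus of $G^\sharp$, we may assume that $V^I$ contains $E$ at the origin.

\emph{Step 3: the contradiction.} We apply Corollary~\ref{bound} to $V^\sharp$, the Levi subgroup $H$ and the type $E$.

For $D_{n+1}$, take $y$ to be twice the fundamental coweight of $\gamma$. Then $\langle\xi,y\rangle=2+2s_0$. A box added to $\{1^{n-1},1\}$ or to $\{1^n,\emptyset\}$ has content at most $1$, so $b_{1/2}(E)=b_1(E)\le2$. We get $4+4s_0\le4$, which is impossible.

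For $E_8$, take $y$ to be the highest coroot. Then $\langle\xi,y\rangle=2+3s_0$. We have $W_{1/2}=W(E_7)\times W(A_1)$, so $b_{1/2}(E)=1$. Every constituent $E'$ of $\Ind_{W(E_7)}^{W(E_8)}E$ satisfies $a(E')\ge a(E)\ge37$. The families of $W(E_8)$ in this range are as follows; see Chapter~4 of \cite{Lu84} or \S~13.2 of \cite{Ca}.
\[
\begin{array}{c|ccccccccc}
a(E') & 37&42&46&47&52&63&74&91&120\\ \hline
a(E'\otimes\sgn) & 7&6&6&5&4&3&2&1&0\\ \hline
-\kappa(E') & 30&36&40&42&48&60&72&90&120
\end{array}
\]
For $E=\phi_{27,37},\phi_{7,46},\phi_{1,63}$ we have $a(E)=37,46,63$. So $b_1(E)$ is at most $35-30$, $45-40$ and $63-60$, respectively. In every case $b(E)\le6$. We get $4+6s_0\le6$, contradicting $s_0\ge1/2$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $k$ be a global field, $\bM$ a maximal Levi subgroup of a quasi-split connected reductive group $\bG$, and $\pi\in\mathscr L(k,\bG,\bM)$. If $i>m/2$, the completed $L$-function $L(s,\pi,r_i)$ is holomorphic except for possible simple poles on the lines $\Re(s)=0$ and $\Re(s)=1$.
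\end{theorem}

\begin{proof}
By Theorem~\ref{halfplane} and \eqref{FE}, only the strip $0<\Re(s)<1$ is in question. By (R1) we may assume that $m=i=1$. By (R2) we may assume that $\bG$ is absolutely almost simple and simply connected. Then $\tilde\alpha$ is a minuscule fundamental weight, which leaves the following cases.

(a) The pair is of type $(D_n,D_{n-1})$ or $(E_7,E_6)$. This is Proposition~\ref{standard}.

(b) The pair is of type $(E_6,D_5)$. Then $\bP'\ne\bP$. By Theorem~\ref{spectral} and Lemma~\ref{order}, $r(s)$ is holomorphic for $\Re(s)>0$, and hence so is $L(s,\pi,r_1)$.

(c) We have $\bG={\rm Sp}_{2n}$ and $\bM=\GL_1\times{\rm Sp}_{2n-2}$. The functorial lift to $\GL_{2n-1}$ respects all local factors and is an isobaric sum of unitary cuspidal representations (\S~7 of \cite{CKPSS} and \S~7 of \cite{Lo}). So $L(s,\pi,r_1)$ is a product of standard $L$-functions, which have no poles in the strip.

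(d) The group $\bG$ is special linear, or $\bM$ is a Siegel Levi subgroup of a split spin group or of ${\rm SU}_{2n}$. By \cite{LS}, $\pi$ occurs in the restriction of a cuspidal representation of the corresponding Levi subgro of $\GL$, ${\rm GSpin}$ or $\rm U$. By (R2), $L(s,\pi,r_1)$ is a Rankin-Selberg, twisted square or Asai $L$-function. Over a number field, apply \cite{MW89} and Theorem~\ref{squarethm}. Over a function field, \cite{LL,GaL,HL} identify it with the completed $L$-function of an $\ell$-adic representation that is pure of weight zero. Such a function has poles only on $\Re(s)=0$ and $\Re(s)=1$.
\end{proof}

Over a number field, the central character shows that at most one imaginary twist of $\pi$ is self-dual. After a normalizing twist, the only possible poles in Theorem~\ref{main} are therefore $s=0$ and $s=1$.

\section{On denominators over function fields}\label{ff}

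Let $k$ be a function field of characteristic $p$, with field of constants $\mathbb F_q$. The restriction on $p$ below enters only through the result quoted from \cite{GHS}.

\begin{theorem}\label{denominator}
Let $p>3$, $\pi\in\mathscr L(k,\bG,\bM)$ and $1\le i\le m$. There are a polynomial $R$ and distinct numbers $a_1,\ldots,a_d$ of absolute value $1$, with $d\ge0$, such that
\[ L(s,\pi,r_i)=\frac{R(q^{-s})}{\prod_j(1-a_jq^{-s})(1-a_jq^{1-s})}. \]
\end{theorem}

\begin{proof}
After an imaginary twist, the central character of $\pi$ has finite order. Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. By \cite{VL}, $\pi$ has a semisimple global parameter $\varsigma$ that matches its Satake parameters. Put $\rho_i=r_i\circ\varsigma$. By \cite{LL}, each irreducible constituent $\rho$ of $\rho_i$ is pure of some real weight $w(\rho)$.

We first show that $|w(\rho)|<1$. Write $2\rho_\bP=c\tilde\alpha$. Twisting $\pi$ by $\chi\circ2\rho_\bP$ twists $\rho_i$ by $\chi^{ci}$. Choose a Hecke character $\chi$ of finite order whose powers, up to a large fixed exponent, are all highly ramified at one place. This is possible because the principal units have no torsion. The central character then shows that no imaginary twist of the new representation is self-dual. By Theorem~\ref{spectral} and \eqref{whittaker},
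\[ \prod_iL^S(1+is,\rho_i\otimes\chi^{ci})\ne0\qquad\text{for }\Re(s)\ge0. \]
By the Grothendieck-Ogg-Shafarevich formula and purity \cite{De}, each $L^S(s,\rho\otimes\chi^{ci})$ is a polynomial in $q^{-s}$ with a zero on $\Re(s)=(1+w(\rho))/2$. Hence $w(\rho)<1$. The same argument for $\tilde\pi$ gives $w(\rho)>-1$.

By \cite{De}, it follows that no $L^S(s,\rho)$ vanishes in $\Re(s)\ge1$. A geometrically trivial constituent $\rho$ therefore gives a pole of $L(s,\pi,r_i)$ on $\Re(s)=1+w(\rho)/2$ whenever $w(\rho)\ge0$. Apply Theorem~\ref{halfplane} to $\pi$ and $\tilde\pi$. It shows that these constituents have weight zero and multiplicity one. By Grothendieck's formula, the completed function $L(s,\rho_i)$ has the shape in the statement.

It remains to show that $L(s,\pi_v,r_i)/L(s,\rho_{i,v})$ is a polynomial for every $v$. Write $\pi_v=\Ind(\tau_\nu)$ as a standard module. Genestier and Lafforgue \cite{GeL} attach to $\tau$ a semisimple parameter, compatibly with twists, parabolic induction and global parameters. By \cite{GHS}, it is the semisimplification of a tempered parameter $\varphi_\tau$. The Langlands-Shahidi $\gamma$-factors of $\tau$ are those of $\varphi_\tau$ (\cite{GL} and \S~7 of \cite{GeL}). Tempered $L$-factors are determined by the zeros of their $\gamma$-factors, so the $L$-factors agree as well.

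Let $(\varphi,\mathsf N)$ be the Weil-Deligne parameter for $\bM$ obtained by twisting $\varphi_\tau$ by $\nu$. Then $L(s,\pi_v,r_i)$ is the $L$-factor of $r_i\circ(\varphi,\mathsf N)$. We claim that the adjoint $L$-factor of $(\varphi,\mathsf N)$ is finite at $s=1$. The weight spaces where $\nu\ge0$ give finite factors, by temperedness. The others give the numerator of the local coefficient of $\tau_\nu$ in $M$. This is finite because the Langlands quotient $\pi_v$ is generic \cite{CS}.

The claim says that the orbit of $\mathsf N$ under the centralizer of $\varphi$ is open, hence dense, in the vector space of monodromy operators compatible with $\varphi$. The Frobenius semisimple parameter of $\varsigma$ at $v$ is $(\varphi,\mathsf N')$ for some $\mathsf N'$ in this space. On each Frobenius eigenspace in the inertia invariants of $r_i\circ\varphi$, semicontinuity gives $\dim\ker\mathsf N\le\dim\ker\mathsf N'$. So $L(s,\pi_v,r_i)^{-1}$ divides $L(s,\rho_{i,v})^{-1}$, as required.
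\end{proof}

\end{document}
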